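# Isogenies of elliptic curves over quadratic fields and Néron–Tate heights on $X_1(p)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a quadratic field. We prove that the cyclic $K$-rational isogenies of elliptic curves without complex multiplication have bounded degree. Momose proved this except when $K$ is imaginary of class number one. We treat those fields by a Vojta inequality on $X_1(p)$ in which one of the two points is a CM point.

## 1 Introduction

### 1.1 Presentation of the results

Serre [Se72] asked whether, over a fixed number field $K$, the mod $p$ representations of all non-CM elliptic curves are surjective for large $p$. The reducible case asks for the non-CM points of $X_0(p)(K)$. It also governs the size of $K$-isogeny classes and the degrees of $\mathbb Q$-curves over $K$. The classical results are the following.

- For $K=\mathbb Q$, one has $p\le163$ (Mazur [Ma78]).
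- For $K$ quadratic, and not imaginary of class number one, $p$ is bounded (Momose [Mo95]; see [Ba] for explicit versions).
- Under GRH, $p$ is bounded if $K$ contains no Hilbert class field of an imaginary quadratic field (Larson–Vaintrob [LV14]).

These results show that $X_0(p)(K)$ consists of cusps for large $p$. That is false for the nine imaginary quadratic fields of class number one, where $X_0(p)$ has $K$-rational CM points for every split $p$. We show that eventually there are no other non-cuspidal points.

**Theorem 1.1.** *For every quadratic field $K$ there is a constant $C_K$ such that every cyclic $K$-rational isogeny of an elliptic curve $E/K$ with $\operatorname{End}(E_{\bar K})=\mathbb Z$ has degree at most $C_K$.*

Our constant is not effective, and we obtain no uniformity in $K$.

Throughout, $p$ runs over an infinite set of primes and is assumed large. We write $A\preceq B$ if $A\ll_\epsilon p^\epsilon B$ for every $\epsilon>0$, and we put $\eta=1/200$. For $u\in X_1(p)(\bar{\mathbb Q})$, let $h(u)$ be the height of $j(u)$. Let $u_f$ be the component of $u-(\text{cusp})$ in $J_1(p)(\bar{\mathbb Q})\otimes\mathbb C$ attached to the newform $f$.

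**Theorem 1.2.** *Let $K$ be imaginary quadratic of class number one, let $E_0/K$ have CM by $\mathcal O_K$, and let $p=\mathfrak p\bar{\mathfrak p}$ split. Put $y=(E_0,Q)\in X_1(p)$, where $Q$ generates $E_0[\mathfrak p]$. Let $x\in X_1(p)(\bar{\mathbb Q})$ be neither a cusp nor a CM point, with $h:=h(x)\succeq p$. Then*
$$\sum_f|\langle x_f,y_f\rangle|^2\preceq h\,p^{-2-\eta}.$$

### 1.2 Overview of the paper

A non-CM curve with a $p$-isogeny gives a point $x$ on which Galois acts almost as it acts on $y$. Summing over a suitable set of newforms, we obtain the contradiction
$$hp^{-2}\underset{(a)}{\ll}\sum\|x_f\|^2\|y_f\|^2\underset{(b)}{=}\sum|\langle x_f,y_f\rangle|^2\underset{(c)}{\preceq}hp^{-2-\eta}.$$
Here:

- (a) comes from the Faltings–Hriljac formula and the Manin–Drinfeld theorem;
- (b) is Kolyvagin's rank one theorem, in Nekovář's form;
- (c) is Theorem 1.2.

For (c) we use Vojta's method [Vo91], which normally needs two points of large height. The $(p-1)/2$ diamond translates of $(x,y)$ compensate for the small height of $y$. The use of a known point together with symmetry goes back to Bombieri's equivariant Thue–Siegel principle [Bo93]. Yuan's bigness theorem is also used in Vojta's method by Yu, Yuan and Zhou [YYZ]. Earlier applications of heights on modular curves include [MU98], [BP11], [LF16] and [Pa18]. The identity behind (a) is the real analogue of the one used in quadratic Chabauty [DLF21].

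Section 2 contains the basic estimates and Section 3 the Vojta inequality. Theorem 1.2 is proved in Section 4, and Theorem 1.1 in Section 5.

## 2 Preliminaries

### 2.1 Modular curves

Let $X=X_1(p)$ classify pairs $(E,P)$, and let $J$ be its Jacobian. The map $j$ has degree $N=(p^2-1)/2$, there are $p-1$ cusps, and the genus satisfies $2g-2=N/6-(p-1)$. The diamond group $G=\mathbb F_p^\times/\pm1$ has order $m=(p-1)/2$.

We index the $g$ newforms of weight two by $f$, with characters $\chi_f$. Each even character occurs $\asymp p$ times. The real Hecke algebra is
$$\mathbb T=\{(t_f):t_{\bar f}=\overline{t_f}\},\qquad (s,t)=\sum_f s_f\overline{t_f},\qquad |t|^2=(t,t).$$
Transposition $t\mapsto t^*$ is complex conjugation of the coordinates.

Let $T_n^\circ$ be the part of $T_n$ given by cyclic isogenies, so that $T_n=\sum_{d^2\mid n,\,p\nmid d}\langle d\rangle T^\circ_{n/d^2}$. A *Hecke curve* in $X\times X$ is one of the $\langle a\rangle T_n^\circ$ or its transpose. We identify it with its image in $\mathbb T$.

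A curve in $X\times X$ is *modular* if it comes from the graph of an element of $\mathrm{GL}_2^+(\mathbb Q)$. By elementary divisors and the Iwahori decomposition at $p$, a modular curve is a Hecke curve, possibly composed with the Fricke involution. In the latter case it exchanges the characters $\chi$ and $\bar\chi$. There are $O(pn)$ modular curves of degree at most $n$.

A Hecke curve of degree $n$ has eigenvalues $O(n^{1/2+\epsilon})$. For Hecke curves of degrees $n,n'\le p^{10}$,
$$(C,C')=g\,n\,\mathbf 1_{C=C'}+O\big(p^\epsilon(p\sqrt{nn'}+nn')\big).\tag{1}$$
This follows from the Hecke relations and the Eichler–Selberg formula. Indeed, after summing that formula over the characters, the traces in the elliptic term for $\langle a\rangle T_n$ lie in two classes mod $p$. All terms except the identity term are then $O(p^\epsilon(p\sqrt n+n))$.

Put $Z=p\log^2p$.

**Lemma 2.1.** *For $t\in\mathbb T$,*
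$$|t|^2\preceq p^{-2}\sum_{a\in G}\sum_{n\le Z}\frac{(\langle a\rangle T_n,t)^2}{n}.$$

*Proof.* Let $F=\sum_{\chi_f=\chi}\overline{t_f}f$. By [HL94], its squared Petersson norm on $\Gamma_0(p)$ is $\succeq p\sum_{\chi_f=\chi}|t_f|^2$.

The region $\operatorname{Im}(-1/p\tau)\ge2$ carries at most half of this norm, by the $q$-expansion at $0$. By Minkowski's theorem, every other point has a representative with $\operatorname{Im}\tau\gg1/p$. So the squared norm is $\ll\sum_n|a_n(F)|^2e^{-cn/p}/n$. The terms with $n>Z$ are negligible. Now sum over $\chi$. ∎

### 2.2 Arakelov theory

Heights and intersection numbers are absolute. Over $\mathbb Z[\zeta_p]$, the curve $X$ has a semistable model that is smooth outside $p$. Its fibre at $p$ consists of two Igusa curves meeting at $\asymp p$ points of bounded thickness [KM85, Ch. 13]. Let $\mathcal X$ be the minimal resolution of this model over the integers of a large number field.

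Put $\bar\xi=N^{-1}j^*\overline{\mathcal O}(1)$, with the Fubini–Study metric. Its height function is $h(u)/N$, and $\bar\xi^2=1/(2N)$. By Manin–Drinfeld, $\xi$ is $\mathbb Q$-linearly equivalent to every cusp. We identify a point $u$ with the class of $u-\xi$.

Let $g_v$ be the Green function with singularity $-\log|z|_v$ and mean zero for $\mu_v=c_1(\bar\xi)_v$. The Faltings–Hriljac formula [Fa84, Zh93] for the Néron–Tate pairing reads
$$\langle u,w\rangle=\frac{h(u)+h(w)}N-\bar\xi^2-\sum_vg_v(u,w)\qquad(u\ne w).\tag{2}$$
Let $i(u,w)\ge0$ be the part of the last sum over the finite places $v\nmid p$. It is a sum of intersection multiplicities on $\mathcal X$.

Around each $u\in X(\mathbb C)$ we choose a chart $|z|\le1$. If a standard cusp parameter has modulus at most $e^{-2\pi}$ at $u$, we rescale a disc of fixed radius in that parameter. Otherwise we rescale a geodesic disc of fixed radius. In these charts the hyperbolic area form is $\gg|dz|^2$, and $N\mu_v\ll|dz|^2$. Let $\bar\omega(u)$ be the degree of the relative dualizing sheaf at $u$, with $\|dz\|=1$.

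Let $\delta_t$ be the canonically metrized pull-back of the Poincaré bundle to $X\times X$ with height function $\langle u,tw\rangle$. Let $\theta_t$ be its restriction to the diagonal. It has degree $2\sum t_f$, and it is nef if all $t_f\ge0$.

**Proposition 2.2.** *At the places above $p$ and $\infty$ we have $g_v\ge-O(\log p/N)$. Moreover, for distinct non-cuspidal $u,w$,*
$$\langle u,w\rangle\le\frac{h(u)+h(w)+O(\log p)}N-i(u,w),\tag{3}$$
$$\|u\|^2,\ \bar\omega(u)=\tfrac16h(u)+O\big(h(u)/p+\log p\big),\tag{4}$$
$$|\theta_t\cdot\bar\xi|\preceq p^{-2}\sum_f|t_f|.\tag{5}$$

Inequality (3) is a form of Mumford's gap principle.

*Proof.* At $p$, the reduction graph has two vertices, which carry $\mu_v$, and $\asymp p$ edges of length $\asymp\log p/p$. Its Green function is the sum of two functions. The first is the nonnegative Dirichlet Green function of an edge. The second is linear on the edges, and its oscillation is at most the resistance between the vertices, which is $O(\log p/p^2)$. This gives the bound at $p$.

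At infinity put $\gamma=g_v(u,\cdot)$. Let $\nu\gg\mu_v$ be the hyperbolic probability measure, and let $\gamma_0$ be a $\nu$-median of $\gamma$. The flux of $\gamma$ through the level $s$ is $2\pi\mu_v(\gamma<s)$. So the truncation of $\gamma$ to $[s,s']$ has Dirichlet integral $\ll(s'-s)\nu(\gamma<s')$. By Selberg's spectral gap, this integral is $\gg N$ times the variance of the truncation. Hence
$$\nu(\gamma\le s)\ll\frac{\nu(\gamma<s')}{N(s'-s)}\quad(s<s'\le\gamma_0),\qquad \nu(\gamma\ge\gamma_0+s)\ll\frac1{Ns}.$$

The first inequality gives exponential decay below $\gamma_0$ at rate $\asymp N$. In the chart at a minimum point, $\gamma-O(|z|^2/N)$ is superharmonic, so $\gamma\le\min\gamma+O(1/N)$ on a set of measure $\gg1/N$. Thus $\min\gamma\ge\gamma_0-O(\log p/N)$.

In the chart at $u$, the function $\gamma+\log|z|-\min\gamma$ is nonnegative and harmonic up to $O(1/N)$. By the second inequality and Harnack's inequality, it is $O(1)$ for $|z|\le1/2$. By the maximum principle, $\gamma\le\min\gamma+O(1)$ elsewhere. Therefore $\int(\gamma-\gamma_0)^+\mu_v\ll\log p/N$. Since $\gamma$ has mean zero, the lower bound and (3) follow.

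We have also shown that $\gamma+\log|z|=O(1)$ at $u$. Adjunction therefore gives
$$\|u\|^2=\bar\omega(u)+2h(u)/N+O(\log p).$$
The form $\Delta(dq/q)^6$ is a section of $\omega^6(6\cdot\text{cusps})$. By its $q$-expansions, its divisor is $j^*\infty$ plus a vertical divisor between $0$ and $6\operatorname{div}(p)$. So $\bar\omega(u)$ equals $h(u)/6+O(\log p)$ minus the total proximity of $u$ to the cusps. That proximity is $O(h(u)/p+\log p)$, by (2) applied to each cusp. This proves (4).

Finally, $\theta_t$ has height zero at the cusps. Intersecting with the section $j^*\infty$ gives
$$\theta_t\cdot\bar\xi=\frac2N\sum_ft_f\int\log\sqrt{1+|j|^2}\;\mu_f,$$
where $\mu_f$ is the probability measure proportional to $|f|^2$. The $q$-expansions at the cusps give $\int_X(1+\log^+|j|)|f|^2\preceq p^2$. Also $\int_X|f|^2\succeq p^2$ by [HL94]. This proves (5). ∎

Write $u^G=m^{-1}\sum_a\langle a\rangle u$. By (3) and (4),
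$$\|u^G\|^2\ll(h(u)+\log p)/p.\tag{6}$$

**Lemma 2.3.** *Let $v_1,\dots,v_W$ be Euclidean vectors with $\|v_i\|^2\le\beta$ and $\langle v_i,v_j\rangle\le\kappa$ for $i\neq j$, where $\kappa\ge0$. Put $c_i=\langle u,v_i\rangle$. Then*
$$\sum c_i^2\ll\beta\|u\|^2+\sqrt\kappa\,\|u\|\sum|c_i|,\qquad \sum c_i^2\ll(\beta+\kappa W)\|u\|^2.$$

*Proof.* We may assume that the $c_i$ have one sign. Pairing $u$ with $\sum|c_i|v_i$ gives the first bound. The second follows by Cauchy–Schwarz. ∎

## 3 A Vojta inequality on $X\times X$

> In Sections 3 and 4, the points $x,y$ are as in Theorem 1.2.

Put $F_1=\{\mathrm{pt}\}\times X$ and $F_2=X\times\{\mathrm{pt}\}$. Numerically, $\delta_t\cdot F_i=0$ and $\delta_s\cdot\delta_t=-2(s,t)$. For a curve $C$, put $d_i=C\cdot F_i$.

### 3.1 Curves of small degree

The commutation argument below is familiar from the study of automorphisms of modular curves [KeM88].

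**Lemma 3.1.** *An irreducible curve $C$ that is neither a fibre nor modular has $d_1,d_2\gg p^2$.*

*Proof.* No form of weight two and prime level has CM. So the representations attached to the $f$ stay irreducible on open subgroups [Ri77]. Two of them that become isomorphic on an open subgroup are twists by a character unramified at $2$. Hence $T=\langle2\rangle^{-1}T_2^2$ is central in $\operatorname{End}(J_{\bar{\mathbb Q}})$.

Put $D=TC-CT$. The divisors $D(u)-D(u')$ are principal, with polar degree at most $18d_1$. The gonality of $X$ is $\gg p^2$ [Ab96]. If $d_1/p^2$ is small, $D(u)$ is therefore independent of $u$. Since $D$ contains no fibres, $TC=CT$.

The image of the cusps under $C$ is then finite and $T$-stable, so it consists of cusps. In the standard upper half-plane coordinates, the finitely many branches of $C$ through pairs of cusps have the form
$$\phi(\tau)=r\tau+s+ce^{2\pi i\nu\tau}+\cdots,\qquad r,\nu\in\mathbb Q_{>0}.$$
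Since $T^kC=CT^k$, we have $4^k\phi(\tau)\equiv\phi'(a\tau+b)$ modulo $\mathbb Q$, for some branch $\phi'$ and some $a,b\in\mathbb Q$.

If $\phi$ has a first exponential term, this gives $4^kr/\nu=r'/\nu'$, which is impossible for large $k$. So $\phi=r\tau+s$. The numbers $4^ks$ take finitely many values modulo $\mathbb Q$, so $s\in\mathbb Q$. Thus $C$ is modular. Transposition gives the statement for $d_2$. ∎

### 3.2 Small sections

For $a\in G$, put
$$\mathbb T_a=\{t\in\mathbb T:\ t_f=0\text{ unless }\chi_f^2\ne1\text{ and }\operatorname{Re}\chi_f(a)<-\tfrac12\}.$$
This space is either zero or of dimension $\gg p^2$. Let $e$ be the projector onto the forms with $\chi_f\neq1$. For $t\in e\mathbb T$ and $A,B>0$, consider
$$\bar M=A\bar\xi_1+B\bar\xi_2-\delta_t,\qquad\bar\xi_i=\mathrm{pr}_i^*\bar\xi.$$

**Lemma 3.2.**

1. *If $t\in\mathbb T_a$, then $-\bar M^3\preceq(A+B)|t|^2p^{-2}$.*
2. *Suppose that $M$ is rational and ample. For large divisible $k$, the bundle $kM$ has a nonzero integral section whose logarithmic sup norms are at most $-k\bar M^3/(3M^2)+o(k)$.*

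*Proof.* (1) Intersection numbers are invariant under $\langle a\rangle\times1$. This map fixes $\bar\xi_1$ and $\bar\xi_2$. Its eigenvalues on $\{\delta_t:t\in\mathbb T_a\}$ have argument in $(2\pi/3,4\pi/3)$. None of them equals $1$, and no product of three of them does. So the terms of $\bar M^3$ that are linear or cubic in $\delta_t$ vanish.

The terms without $\delta_t$ are nonnegative. The Faltings–Hriljac formula on the fibres gives $\delta_t^2\cdot\bar\xi_i=-\theta_{t^*t}\cdot\bar\xi$. Now apply (5).

(2) Choose an elliptic curve over a number field with a Weierstrass equation of unit discriminant. Its Lattès map defines a canonical metric on $\mathcal O(1)$. Let $\bar\Lambda$ be the pull-back of this metrized bundle by $j$. It is nef and $\bar\Lambda^2=0$. Its metric is the standard one at the finite places, and its archimedean curvature is positive outside finitely many points.

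For $\varepsilon>0$, write
$$\bar M=\bar R+\mathrm{pr}_1^*(A\bar\xi-\varepsilon\theta_e)+\mathrm{pr}_2^*\Big(B\bar\xi-\frac{\theta_{t^*t}}{4\varepsilon}\Big).$$
Here $\bar R$ is the nef bundle with height $\|\sqrt\varepsilon\,eu-tw/(2\sqrt\varepsilon)\|^2$.

The group $G$ acts trivially on the reduction graph, so $eJ$ has good reduction over $\mathbb Q(\zeta_p)$. Thus both $\theta$'s come from $\mathcal X$, and they have degree zero on the components contracted by $j$. Perturb their archimedean metrics so that their curvature vanishes near the points where the curvature of $\bar\xi$ or $\bar\Lambda$ degenerates. These perturbations can be taken arbitrarily small, both uniformly and in curvature mass.

For small $\varepsilon$, the first bracket is then semipositive. The second becomes semipositive after adding $s\bar\Lambda$ with $s$ large. So, up to a perturbation that we let tend to zero, $\bar L=\bar M+c+s\,\mathrm{pr}_2^*\bar\Lambda$ is nef for some constant $c$.

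Yuan's theorem [Yu08, Theorem 2.2] states that, for nef $\bar L,\bar L'$ on an arithmetic threefold,
$$\chi_{\sup}\big(k(\bar L-\bar L')\big)\ge\frac{k^3}6(\bar L^3-3\bar L^2\bar L')+o(k^3).$$
Take $\bar L'=s\,\mathrm{pr}_2^*\bar\Lambda$. Since $\bar\Lambda^2=0$, the bracket on the right is exactly $(\bar M+c)^3$. As $h^0(kM)\sim k^2M^2/2$, removing $c$ gives $\chi_{\sup}(k\bar M)\ge k^3\bar M^3/6+o(k^3)$. Minkowski's theorem concludes the proof. ∎

### 3.3 The inequality

Put
$$\Gamma=p^{-\eta}\sqrt h,\qquad B=p^{1-4\eta}\sqrt h.$$

**Proposition 3.3.** *Let $t\in\mathbb T_a$. Suppose that $|t|\le p$ and that $|(t,C)|\le B\deg C/10$ for every Hecke curve $C$. Then $\langle x,ty\rangle\le\Gamma$.*

*Proof.* Suppose that $\langle x,ty\rangle>\Gamma$. With $c_0$ a large absolute constant, put
$$A=c_0p^2/B,\qquad r=\lceil h\rceil,\qquad \lambda=\Gamma/(r\log^2p).$$
Then $\lambda m=o(A)$, $\lambda r=o(B)$ and $\lambda^2mr\succeq p^{1-2\eta}$.

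*Step 1: a nef class.* At each of the $m$ points $(\langle b\rangle x,\langle b\rangle y)$, $b\in G$, blow up $r$ times along the fibre $\{\langle b\rangle x\}\times X$. Let $\mathcal E$ be the sum of the total transforms of all exceptional curves. Then $\mathcal E^2=-mr$. For a strict transform $\tilde C$ we have $\mathcal E\cdot\tilde C=\sum_bv_b(C)$, where $v_b$ is the monomial valuation with weights $(r,1)$ at the $b$-th point. Put
$$L_0=AF_1+BF_2-\delta_t-\lambda\mathcal E.$$

Let $C$ be irreducible and not a fibre. Then $v_b(C)\le d_1$. Adjunction gives
$$-C^2\le-\tilde C^2\ll p^2(d_1+d_2).\tag{7}$$
If $C$ is not modular, the right side is $\ll d_1d_2$ by Lemma 3.1. The Hodge index theorem then gives $|\delta_t\cdot C|\ll p\sqrt{d_1d_2}$. If $C$ is a Hecke curve, then $|\delta_t\cdot C|\le Bd_2/5$. For the other modular curves $\delta_t\cdot C=0$. In all cases,
$$L_0\cdot\tilde C\ge\tfrac12(Ad_1+Bd_2).\tag{8}$$
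The class $L_0$ is also nonnegative on the exceptional curves and on the strict transforms of fibres. So it is nef.

*Step 2: a nef class of small square.* Let
$$\mathcal U=\{s\in\mathbb T_a:(s,t)=0,\ \langle x,sy\rangle=0\}.$$
The set of $s\in\mathcal U$ for which $L_0-\delta_s$ is nef is nonempty, closed and convex. It satisfies $|s|\ll p$, because $L_0^2\ll p^2$. Take an extreme point $s$ and put $L=L_0-\delta_s$. We claim that $L^2\preceq p^{8\eta}$.

We may assume that $L^2>0$. By Kodaira's lemma, the nef cone near $L$ is cut out by the finitely many curves orthogonal to $L$. By extremality, their linear forms span $\mathcal U^*$. So there are $\gg p^2$ distinct curves $\tilde C_i$ orthogonal to $L$, with $C_i$ not a fibre. They have negative squares. Put
$$D=\sum_i\frac{L_0\cdot\tilde C_i}{|\tilde C_i^2|}\tilde C_i,\qquad \sigma=L_0\cdot D=\sum_i\frac{(L_0\cdot\tilde C_i)^2}{|\tilde C_i^2|}.$$
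Distinct curves meet nonnegatively, so $-D^2\le\sigma$. Cauchy–Schwarz in the negative definite space $L^\perp$ gives
$$\sigma\le(L_0\cdot L)^2/L^2=(L_0^2)^2/L^2\ll p^4/L^2.$$

By (7) and (8), a non-modular curve contributes $\gg p^2$ to $\sigma$. A modular curve of degree $n$ contributes $\gg B^2n/p^2$. By the count of modular curves, at least half of the $C_i$ are non-modular or have degree $\gg p$. Since $h\succeq p$, we get $\sigma\succeq p^{4-8\eta}$. This proves the claim.

It follows that $M=AF_1+BF_2-\delta_{t+s}$ is nef, with
$$M^2=L\cdot M=L^2+\lambda^2mr\sim\lambda^2mr.$$
By Lemma 3.2(1), $-\bar M^3\preceq B$. At each of our $m$ points, the height for $\bar M$ is
$$\frac{Ah+Bh(y)}N-\langle x,ty\rangle<-\frac\Gamma2.$$
Replace $M$ by a nearby rational ample class of the form considered in Section 3.2. All these estimates persist.

*Step 3: the index.* Lemma 3.2(2) gives a section of $kM$ with logarithmic norms
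$$\preceq kB/p^{1-2\eta}=kp^{-\eta}\Gamma.$$
Intersect the strict transform of its divisor with the nef class $L$. This shows that $v_b\le2k\lambda r$ for some $b$.

Choose a nonzero Taylor coefficient at that point, of order $(i_1,i_2)$ with $ri_1+i_2=v_b$. It is a well-defined element of the fibre of $kM\otimes(\omega^{i_1}\boxtimes\omega^{i_2})$. It is integral, because sections of $\mathcal X$ lie in the smooth locus.

In our charts the Bergman kernel is $O(1)$ near the centre. So the curvature of $\bar M$ there is $O(p+(A+B)/N)$. Apply Cauchy's estimate on polydiscs of radius $1/p$, and then the product formula and (4). We get
$$0\le-\tfrac12k\Gamma+o(k\Gamma)+O(i_1h+i_2\log p).$$
Hence $v_b\gg k\Gamma/\log p$. This contradicts $v_b\le2k\Gamma/\log^2p$. ∎

## 4 The Hecke components of $x$ and $y$

A curve that is $n$-isogenous to $E_0$ has height $O(\log 2n)$. By (3), for every effective divisor $D$ supported on curves isogenous to $E_0$ with degree at most $p^{10}$,
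$$\langle x,D\rangle\le\kappa\deg D,\qquad\text{where }0\le\kappa\preceq h/p^2.\tag{9}$$

### 4.1 The CM point

**Proposition 4.1.** $\sum_f\|y_f\|^4\preceq p^{-2}$.

*Proof.* Let $\mathcal W$ be the set of points occurring in some $\langle a\rangle T_ny$ with $n\le Z$. Put $c_w=\langle y,w\rangle$.

The operator $\sum_ne^{-2\pi n/Z}T_n$ has eigenvalues $f(i/Z)$. These are $O(p^{-10})$, by the Fricke involution. So
$$\sum_{a,n}e^{-2\pi n/Z}\langle y,\langle a\rangle T_ny\rangle=O(1).$$
Expand this sum into points. The point $y$ occurs through endomorphisms of $E_0$ and contributes $\preceq p$. The other positive terms contribute $\preceq p$ by (3). Hence $\sum_{\mathcal W}|c_w|\preceq p$. Lemma 2.3 now gives $\sum_{\mathcal W}c_w^2\preceq1$.

Let $E_w$ be the curve underlying $w$. The $\mathcal O_K$-module $\operatorname{Hom}(E_0,E_w)$ is free of rank one; let $n_w$ be the degree of a generator. Counting points with multiplicity, we have for $n\le Z$
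$$\sum_{w\in\langle a\rangle T_ny}\frac1{n_w}\preceq1,$$
and for each $w$
$$\sum_{a,\ n\le Z:\ w\in\langle a\rangle T_ny}\frac1n\ll\sum_{0<\mathrm N\alpha\le Z}\frac1{n_w\mathrm N\alpha}\preceq\frac1{n_w}.$$
By Cauchy–Schwarz, $\sum_{a,\,n\le Z}\langle y,\langle a\rangle T_ny\rangle^2/n\preceq\sum c_w^2\preceq1$. Apply Lemma 2.1. ∎

### 4.2 The non-CM point

**Proposition 4.2.** $\sum_f\big(\|x_f\|^2-2h/N\big)^2\preceq h^2p^{-5/2}$.

*Proof.* Let $[\theta_t]$ be the class of $\theta_t-(\deg\theta_t)\xi$ in $J(\bar{\mathbb Q})\otimes\mathbb R$. Define $\rho\in\mathbb T$ by $(t,\rho)=-\langle[\theta_t],x\rangle$.

Intersect $\theta_t$ with the flat extension of $x-\xi$. The Faltings–Hriljac formula gives
$$\langle x,tx\rangle=(\deg\theta_t)\Big(\frac hN-\bar\xi^2\Big)+(t,\rho)+\theta_t\cdot\bar\xi-\sum_v\int g_v(x,\cdot)\,c_1(\theta_t)_v.$$
Take for $t$ the projector onto $\{f,\bar f\}$. Its curvature is nonnegative, so Proposition 2.2 gives
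$$\|x_f\|^2=2h/N+\rho_f-d_f,\qquad -d_f\preceq p^{-2}.$$

The canonical class of $X$ is cuspidal, so $\sum\rho_f=0$. By (4), $\sum|d_f|\preceq h/p$. Also $d_f\le2h/N+|\rho_f|$. Hence $\sum d_f^2\preceq h^2p^{-3}+|\rho|^2$. It remains to prove that $|\rho|^2\preceq hp^{-3/2}$.

For a Hecke curve $C$ other than the diagonal, $(C,\rho)=\langle\operatorname{Fix}C,x\rangle$. The cusps contribute nothing. Take $C=\langle a\rangle T_n^\circ$ with $n\le Z$. Its other fixed points come from triples $(E,P,\alpha)$, where $\alpha\in\operatorname{End}E\smallsetminus\mathbb Z$ has norm $n$ and $a\alpha P=\pm P$. Each such branch is transversal to the diagonal.

The trace of $\alpha$ is $\pm(a^{-1}+na)$ mod $p$, so it takes at most two values. Also $\alpha$ is not scalar mod $p$, because its discriminant is less than $p^2$ in absolute value. By the class number bound, the non-cuspidal part of $\operatorname{Fix}C$ is a sum of $\preceq\sqrt n$ orbits of $G$.

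For the orbit $O$ of a point $w$, put $v_O=\sum_a\langle a\rangle w$, and let $D_O$ be its discriminant. Cauchy–Schwarz gives
$$\sum_{a,\,n\le Z}\frac{(\langle a\rangle T_n,\rho)^2}n\preceq\sum_O\langle x,v_O\rangle^2\sum_{\substack{\alpha\notin\mathbb Z\\ \mathrm N\alpha\le Z}}\frac1{\sqrt{\mathrm N\alpha}}\preceq\sum_O\langle x,v_O\rangle^2\sqrt{\frac p{|D_O|}}.$$

Here $|D_O|\le4Z$, so these CM points have height $\preceq1$ by Siegel's class number bound. Thus $\|v_O\|^2\preceq p$, and $\langle v_O,v_{O'}\rangle\preceq1$ for $O\ne O'$. There are $\preceq D^{3/2}$ orbits with $|D_O|\le D$. Lemma 2.3, applied to $x^G$, gives together with (6)
$$\sum_{|D_O|\le D}\langle x,v_O\rangle^2\preceq h(1+D^{3/2}/p).$$
So the previous sum is $\preceq h\sqrt p$. Lemma 2.1 finishes the proof. ∎

### 4.3 Proof of Theorem 1.2

Define $z\in\mathbb T$ by $(t,z)=\langle x,ty\rangle$. We must bound $|z|^2$.

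*Step 1: duality.* Consider the norm
$$\|t\|_*=\max\Big(\frac{|t|}p,\ \sup_C\frac{|(t,C)|}{B\deg C}\Big),$$
where $C$ runs over the Hecke curves. It is $G$-invariant.

Fix a smooth even function $\varphi$ on the unit circle, with mean $1$ and support in $\operatorname{Re}<-1/2$. Let $e'$ be the projector onto the forms with $\chi_f^2\ne1$. The operator $e'\varphi(\langle a\rangle)$ maps $\mathbb T$ into $\mathbb T_a$. It is a combination of diamond operators whose coefficients have bounded absolute sum. Let $\psi$ be its average over $a$. Proposition 3.3 gives $|(t,\psi z)|\ll\Gamma\|t\|_*$ for all $t\in\mathbb T$.

We have $\psi_f=1+O(1/\operatorname{ord}\chi_f)$. Propositions 4.1 and 4.2 then give $|z-\psi z|^2\preceq hp^{-9/4}$. By duality of norms, we can write
$$z=\Pi+z',\qquad \Pi=\sum_Cc_C\,C,\qquad\sum|c_C|\deg C\ll\frac\Gamma B=p^{-1+3\eta},\qquad|z'|\ll p^{-1-\eta}\sqrt h.$$
By the eigenvalue bound, the terms with $\deg C>p^{2+9\eta}/h$ can be moved into $z'$, and we do so.

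Put $s_C=g\,c_C\deg C$. By (1), for $C$ of degree $n\le p^2$,
$$\sum_{C'}|s_{C'}|\ll p^{1+3\eta},\qquad |(\Pi,C)-s_C|\preceq p^{3\eta}\sqrt n.\tag{10}$$
Since $|z|^2=(z,\Pi)+(z,z')$, it suffices to prove
$$\sum_C\frac{|s_C|\,|(C,z)|}{\deg C}\preceq hp^{-\eta}.\tag{11}$$

The terms with $|(C,z)|\le hp^{-1-4\eta}\deg C$ satisfy this bound by (10). By (9), they include all terms with $(C,z)\ge0$.

Split the other terms into $\preceq1$ dyadic sets $\mathcal V$, on which $\deg C\asymp R$ and $-(C,z)\asymp I$. Let $V=\#\mathcal V$. We have
$$hR\ll Ip^{1+4\eta},\qquad R\preceq Ip^{4\eta},\qquad I\preceq\sqrt{hR}\ll p^{1+9\eta/2}.\tag{12}$$

Suppose that $V\le p$ and $VR\le p^2$. By (1), every signed sum of the curves of $\mathcal V$ has norm $\preceq p\sqrt{VR}$. Pair $\Pi=z-z'$ with $\sum_{\mathcal V}\operatorname{sign}(s_C)\,C$ and use (10). This shows that the contribution of $\mathcal V$ to (11) is
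$$\preceq\frac IR\Big(VI+p^{-\eta}\sqrt{hVR}+Vp^{3\eta}\sqrt R\Big).\tag{13}$$

*Step 2: the case $I<p^{20\eta}$.* Here $hR\ll p^{1+24\eta}$. By (6),
$$\Big|\sum_a(\langle a\rangle C,z)\Big|=m\,|\langle x^G,Cy^G\rangle|\preceq\sqrt{hR}.$$
By (9), the positive terms of this sum total $\preceq hR/p\le\sqrt{hR}$. There are $O(R)$ orbits of Hecke curves of degree $\asymp R$. So $VI\preceq R\sqrt{hR}$, and hence $V\preceq p^{1/2+16\eta}$. Then (13) is $\preceq p^{3/4+40\eta}\preceq hp^{-\eta}$.

*Step 3: the case $I\ge p^{20\eta}$.* We claim that
$$VI^2\le hRp^{-\eta}.\tag{14}$$
Given this, (12) shows that (13) applies and is $\preceq hp^{-\eta}$.

Suppose that (14) fails. Shrink $\mathcal V$ to a minimal subset for which it still fails. By (12), $VI\le p^{1+5\eta}$. Put $Y=p^{1+6\eta}/(VI)$. Then
$$Y\ge p^\eta,\qquad VY\le p,\qquad RY\le Ip^{8\eta},\qquad VRY^2\le p^{1+14\eta}.$$

For a split prime $\ell=\alpha\bar\alpha\ne p$, put $C_\ell=\langle\alpha\bmod\mathfrak p\rangle^{-1}T_\ell$. The divisor $C_\ell y-y$ is effective, because $\alpha$ is an endomorphism of $E_0$. For $C\in\mathcal V$ and $\ell\in[Y,2Y]$, (9) therefore gives
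$$(CC_\ell,z)\le(C,z)+O(\kappa RY)\le-cI$$
with an absolute constant $c>0$.

Let $\Theta$ be the sum of these $CC_\ell$. For each $C$ we omit the $O(1)$ primes $\ell$ that divide its isogeny degree. Each summand is then a Hecke curve, and each Hecke curve occurs $O(1)$ times. We have
$$-(\Theta,z)\succeq VYI=p^{1+6\eta}.$$

On the other hand, (1) gives $|\Theta|\preceq pY\sqrt{VR}$. Since (14) fails,
$$|(\Theta,z')|\preceq p^{-\eta}Y\sqrt{hVR}\le p^{-\eta/2}VYI.$$
By (10),
$$|(\Theta,\Pi)|\preceq p^{1+3\eta}+VYp^{3\eta}\sqrt{RY}\ll p^{-3\eta}VYI.$$
These three estimates are incompatible. This proves (14), and with it the theorem. ∎

## 5 Isogenies over quadratic fields

Let $E/K$ have a $K$-rational $p$-isogeny, and let $\lambda:G_K\to\mathbb F_p^\times$ be the character on its kernel. Momose [Mo95, Theorem A] shows that for large $p$ the character $\lambda$ is of one of three types. Over a quadratic field, types 1 and 2 occur for only finitely many $p$ [Mo95, Theorem 3 and Proposition 1].

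In type 3, the field $K$ is imaginary of class number one, $p=\mathfrak p\bar{\mathfrak p}$ splits, and
$$\lambda(\mathrm{Frob}_{(\gamma)})^{12}\equiv\gamma^{12}\pmod{\mathfrak p}\qquad\text{for all primes }(\gamma)\nmid p.\tag{15}$$

> From now on $E$ has no CM and satisfies (15). We put $x=(E,P)$, where $P$ generates the kernel, and we take $y$ as in Theorem 1.2.

### 5.1 Lower bounds for the heights

**Lemma 5.1.** $h(x)\succeq p$.

*Proof.* Consider the primes $\mathfrak l=(\gamma)$ above split rational primes $5\le\ell<p$. If $E$ is potentially multiplicative at $\mathfrak l$, then $\gamma^{12}$ or $\bar\gamma^{12}$ is $1$ mod $\mathfrak p$. This happens for $O(1)$ primes.

Otherwise $E$ acquires good reduction over a totally ramified extension. Let $\pi$ be the Frobenius of the reduction, with trace $b$. By (15),
$$b\equiv\zeta\gamma+\zeta^{-1}\bar\gamma$$
for some $\zeta\in\mu_{12}$, modulo a fixed prime of $K(\mu_{12})$ above $\mathfrak p$. If $\zeta\in K$, both sides are integers of size $O(\sqrt p)$. They are then equal, and $\mathbb Q(\pi)=K$.

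Suppose that $\zeta\notin K$. The solutions $(b,\gamma)\in\mathbb Z\times\mathcal O_K$ of the congruence form a lattice of index at least $p$. Taking norms shows that its vectors of length less than $cp^{1/8}$ satisfy the equation exactly. The exact solutions have rank at most one, since otherwise $\zeta\in K$. So the second successive minimum is $\gg p^{1/8}$, and there are $O(p^{7/8})$ solutions of length $O(\sqrt p)$.

Thus $\mathbb Q(\pi)=K$ for a set of primes with $\sum\log\ell\gg p$. At each place above such a prime, Deuring's lifting theorem gives a CM point $w=(E',P')$ with the same reduction as $x$. The conductor of $E'$ is at most $2\sqrt p$, and $\langle P'\rangle$ is one of the two $\operatorname{End}(E')$-stable lines. Both points are defined over an extension of $K_{\mathfrak l}$ with bounded ramification.

Let $D$ be the sum of all CM points of this kind. It consists of $\preceq p$ orbits of $G$, and $\sum_{w\in D}i(x,w)\gg p$. By (3), $\|D\|\preceq p$ and
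$$\langle x,D\rangle\le-cp+O\big(p^\epsilon(h+1)\big).$$
By (6), $|\langle x,D\rangle|\preceq\sqrt{(h+1)p}$. The lemma follows. ∎

Let $e_{12}$ be the average of the $\langle a\rangle$ with $a^{12}=1$. Let $\mathcal F$ be the set of newforms on which it acts as $1$.

**Lemma 5.2.** $\|e_{12}y\|\gg1$.

*Proof.* Fix a split prime $\ell=\alpha\bar\alpha\ge5$. Write $T_\ell y=D+D'$ with $D=\langle\alpha\rangle y+\langle\bar\alpha\rangle y$. The points of $D'$ have conductor $\ell$, so they are not diamond translates of $y$.

At every place above $\ell$, the reduction of $E_0$ is potentially ordinary. So each point of $D'$ has the same reduction as a point of $D$. The ramification involved is bounded independently of $p$. By (3), $\langle e_{12}D,e_{12}D'\rangle\le-c+o(1)$ with $c>0$. Both vectors have norm $O(\|e_{12}y\|)$. ∎

### 5.2 Rank one

We use the following theorem of Nekovář [Ne07, Theorem 3.2]. Let $A$ be a simple non-CM quotient over $\mathbb Q$ of the Jacobian of a modular curve whose level group contains the scalars. Let $\tau$ be a complex embedding of $\operatorname{End}_{\mathbb Q}A$, and let $\beta$ be a finite order character of $G_K$. Suppose that a point with CM by $K$ has nonzero image in the $(\tau,\beta)$-eigenspace of $A(\bar K)\otimes\mathbb C$. Then this eigenspace has dimension one.

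**Lemma 5.3.** *For $f\in\mathcal F$, the vectors $x_f$ and $y_f$ are linearly dependent.*

*Proof.* We may assume that $y_f\ne0$. The character of $G_K$ on $E_0[\mathfrak p]$ also satisfies (15). So $G_K$ acts on $x_f$ and on $y_f$ through the same character $\chi_f\circ\lambda$. We reduce to Nekovář's setting by twisting.

Let $X'/\mathbb Q$ classify triples $(E,C,\iota)$, where $C$ has order $p$ and $\iota:C\to E[p]/C$ is an isomorphism. Its level group contains the scalars. Let $[c]$ be the automorphism that multiplies $\iota$ by $c$. The Weil pairing and a choice of $\zeta_p$ give an isomorphism $\phi$ from $X$ onto a geometric component of $X'$. If $\varpi$ is the mod $p$ cyclotomic character, then
$$\phi\langle a\rangle=[a^{-2}]\phi,\qquad \sigma\phi=[\varpi(\sigma)]\phi\sigma,\qquad T_\ell\phi=[\ell]\phi T_\ell.$$

Choose a character $\nu$ with $\nu^{-2}=\chi_f$. Let $\Phi$ be $\phi_*$ followed by the projector onto the $\nu$-eigenspace of the $[c]$. On the $f$-part, $\Phi$ is injective and twists the Galois action by $\nu\circ\varpi$.

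Choose a simple quotient $A$ and an embedding $\tau$ for which the image of $\Phi(y_f)$ is nonzero. Since $f$ has no CM, the $f$-part of $J_{\bar{\mathbb Q}}$ is simple in the isogeny category with complex coefficients. So $A$ has no CM, and the $f$-part maps injectively to the $\tau$-part of $A$.

The projector onto $f$ is a polynomial in Hecke operators. Hence the image of $\Phi(y_f)$ is a complex combination of images of the CM point $\phi(y)$ under homomorphisms defined over $\mathbb Q$. One of these has a nonzero $(\tau,\beta)$-component, where $\beta=(\chi_f\circ\lambda)(\nu\circ\varpi)$. By Nekovář's theorem that eigenspace is a line. It contains the images of both $x_f$ and $y_f$. ∎

### 5.3 Conclusion of the proof

*Proof of Theorem 1.1.* Suppose that infinitely many primes occur. By Momose's results we are in the situation above, and by Lemma 5.1 the results of Section 4 apply. Lemma 5.3, Propositions 4.1 and 4.2, and Lemma 5.2 give
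$$\sum_{f\in\mathcal F}|\langle x_f,y_f\rangle|^2=\sum_{f\in\mathcal F}\|x_f\|^2\|y_f\|^2=\frac{2h}N\|e_{12}y\|^2+O(hp^{-9/4+\epsilon})\gg hp^{-2}.$$
This contradicts Theorem 1.2. So only finitely many primes $\ell$ divide the degrees in question.

For each such $\ell$, choose $k$ so that $X_0(\ell^k)$ has genus at least $2$. By Faltings's theorem, only finitely many $j$-invariants admit a cyclic $\ell^k$-isogeny over $K$. For each non-CM one, the degrees of the cyclic $K$-isogenies are bounded [Se72]. Hence the exponent of $\ell$ is bounded as well. ∎

**Question 5.4.** The proof needs a CM point on the same twist of $X_1(p)$ as $x$. When $K$ varies, such points have degree comparable to the class number of $K$. Can $C_K$ nevertheless be taken independent of $K$?
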